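\documentclass[11pt,leqno]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{proposition}{\bf Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}

\begin{document}
\title{Asymptotics of the radial solutions of the Cauchy problem\\
for the energy-critical heat equation\\ in dimensions three, four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ be a radial solution, of any sign, of
$$
\partial_tu=\Delta u+|u|^{\frac{4}{N-2}}u\quad\mbox{in}\quad{\bf R}^N\times(0,T),\qquad N=3,4,5,
$$
which stays bounded in $\dot H^1$. We determine all of its possible asymptotic behaviors.
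A global solution with rapidly decaying initial function either decays at least as fast as the Gauss kernel,
or approaches one rescaled steady state whose scale follows a law from an explicit countable list.
A solution which blows up does so at one of the rates predicted by Filippas, Herrero and Vel\'azquez.
Every rate in both lists is attained.
\end{abstract}

\section{Introduction}
Let $N\in\{3,4,5\}$ and $p=(N+2)/(N-2)$, and let $u$ solve
\begin{equation}
\label{eq:1.1}
\left\{
\begin{array}{ll}
\partial_tu=\Delta u+|u|^{p-1}u\quad&\mbox{in}\quad{\bf R}^N\times(0,T),\vspace{3pt}\\
u(x,0)=\varphi(x)&\mbox{in}\quad{\bf R}^N.
\end{array}
\right.
\end{equation}
Here $\varphi\in\dot H^1\cap L^\infty$ is radial and may change sign, and $T\le\infty$ is the maximal existence time. We assume
\begin{equation}
\tag{$B$}
\sup_{0<t<T}\|\nabla u(t)\|_{L^2({\bf R}^N)}<\infty.
\end{equation}
When $T=\infty$ we also assume that, for some $C$, $c>0$,
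\begin{equation}
\tag{$G$}
|\varphi(x)|\le Ce^{-c|x|^2},\qquad x\in{\bf R}^N.
\end{equation}

Suppose first that $T=\infty$ and $|u|^{p-1}\le C(1+t)^{-A}$ with $A>1$.
Ishige and Kawakami \cite{IK} expanded such solutions to high order by following their moments (see also \cite{IIK}).
At the Sobolev exponent this hypothesis can fail, because of the steady states, or bubbles,
$$
W_\lambda(x)=\alpha\lambda^m(\lambda^2+|x|^2)^{-m},\qquad m=\frac{N-2}{2},\quad \alpha=(N(N-2))^{m/2}.
$$
A solution may approach $\pm W_{\lambda(t)}$ with $\lambda(t)\to0$, in finite or in infinite time.
To complete the asymptotic theory one has to find out which functions $\lambda(t)$ occur.

For $T<\infty$, Filippas, Herrero and Vel\'azquez \cite{FHV} predicted by matched asymptotics a discrete sequence of rates.
With the form given for $N=5$ in \cite{H}, they are
\begin{equation}
\label{eq:1.2}
R_k^-(t)=\left\{
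\begin{array}{ll}
(T-t)^{2k}&\mbox{if}\quad N=3,5,\vspace{3pt}\\
(T-t)^k|\log(T-t)|^{-\frac{2k}{2k-1}}&\mbox{if}\quad N=4,
\end{array}\right.
\qquad k=1,2,\dots.
\end{equation}
Examples were constructed in \cite{DMWZZ} for $N=3$, in \cite{S} and \cite{LSW} for $N=4$ and $k=1,2$,
and in \cite{DMW5} and \cite{H} for $N=5$. Such radial solutions must change sign \cite{MM}.
For $T=\infty$, Fila and King \cite{FK} predicted the behavior of positive solutions,
and examples were constructed in \cite{DMW3}, \cite{WZZ} and \cite{LWZZ}.

Less is known about arbitrary solutions. Aryan \cite{A} proved that a radial solution satisfying $(B)$ decomposes into bubbles,
and T.~Kim \cite{TK} excluded bubble trees in low dimensions.
For $N\ge7$ the scales were classified by Kim and Merle \cite{KM} (see also \cite{CMR}).
Classifications of rates for other problems are found in \cite{Mi} and \cite{BC}.
To our knowledge it has remained open, in each of the dimensions $3$, $4$ and $5$, whether the list \eqref{eq:1.2} is complete,
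and which rates are possible for sign-changing global solutions.

We answer both questions. The list \eqref{eq:1.2} is complete, and the list for $T=\infty$ is
\begin{equation}
\label{eq:1.3}
\begin{array}{c|ccc}
 & N=3 & N=4 & N=5\\ \hline
R_0^+(t) & t^{-1} & (\log t)^{-1} & 1\\
R_k^+(t),\ k\ge1 & \ t^{-2k-1}\ & \ t^{-k}(\log t)^{-\frac{2k+2}{2k+1}}\ & \ t^{-2k-1}
\end{array}
\end{equation}
All the rates in \eqref{eq:1.2} and \eqref{eq:1.3} are attained by compactly supported initial functions.
The precise statements are in Section~4.

As in \cite{IK}, we follow the moments of the solution, but the bubble changes them.
For $N=3$ they must be taken against singular eigenfunctions, and for $N=4,5$ one singular moment must be added.
The errors in the moment equations are then controlled by the energy dissipation.
One weighted estimate, whose constant grows only polynomially with the exponent of the weight,
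excludes decay of infinite order, singles out a dominant moment, and also yields the existence theorem.
Several ingredients are borrowed. The similarity variables are those of \cite{EK} and \cite{GK}.
The control of the remainder by the dissipation and the correction of the modulation parameter are in the spirit of \cite{CMR}, \cite{JL} and \cite{KM}.
Estimates in spectral gaps go back to \cite{AN}, and dominant mode arguments for blow-up to \cite{FKo}.

Section~2 fixes notation and collects known facts. Section~3 describes solutions near one bubble.
The main theorems are stated in Section~4. The classification is proved in Section~5, and the solutions are constructed in Section~6.

\section{Notation and preliminary results}
\subsection{Notation and similarity variables}
We write $a\preceq b$ if $a\le Cb$, $a\asymp b$ if $a\preceq b\preceq a$, and $a\sim b$ if $a/b\to1$.
All functions of the space variable are radial, and $B_r=\{|y|<r\}$.
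Fix $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $f(w)=|w|^{p-1}w$, $\Lambda=y\cdot\nabla+m$ and
$$
V_\nu=pW_\nu^{p-1},\qquad L_\nu=\Delta+V_\nu,\qquad \Phi_\nu=\frac{|y|^2-\nu^2}{(|y|^2+\nu^2)^{m+1}},\qquad c_N=2m|S^{N-1}|.
$$
Then $\partial_\nu W_\nu=m\alpha\nu^{m-1}\Phi_\nu$, $L_\nu\Phi_\nu=0$, $-\Delta\Phi_0=c_N\delta_0$, $\int W_\nu^p=\alpha c_N\nu^m$, and
\begin{equation}
\label{eq:2.1}
|\Phi_\nu|\le|y|^{-2m},\qquad|\partial_\nu\Phi_\nu|\preceq\nu(\nu+|y|)^{-N},\qquad V_\nu\preceq\nu^{1/2}|y|^{-5/2}.
\end{equation}

If $T<\infty$, put $\sigma=-1$ and $\tau=T-t$. If $T=\infty$, put $\sigma=1$ and $\tau=t+t_*$, where $t_*\ge1/c$ with $c$ as in $(G)$.
The function $w(y,s)=\tau^{m/2}u(\sqrt\tau\,y,t)$, $s=\sigma\log\tau$, satisfies
\begin{equation}
\label{eq:2.2}
w_s=-Aw+f(w),\qquad A=-\Delta-\frac\sigma2\Lambda.
\end{equation}
For $\sigma=0$ this is the original equation. For $\sigma=\pm1$ let $\rho=e^{\sigma|y|^2/4}$,
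let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the norm of $L^2(\rho\,dy)$, and let $\cH=H^1(\rho\,dy)$.
The operator $A$ is self-adjoint and $\langle A\phi,\phi\rangle\asymp\|\phi\|_\cH^2$.
We have $w(s)\in\cH$ and
\begin{equation}
\label{eq:2.3}
\frac{d}{ds}\cE(w)=-\|w_s\|^2,\qquad \cE(w):=\frac12\langle Aw,w\rangle-\frac1{p+1}\int|w|^{p+1}\rho\,dy.
\end{equation}

Let $A^*=-\Delta+\frac\sigma2(y\cdot\nabla+N-m)$, so that $A^*(\rho\psi)=\rho A\psi$. Put
$$
\kappa_{-1}=\sigma\Big(1-\frac m2\Big),\qquad \zeta=[\Delta,\chi]\Phi_0-\frac\sigma2\Phi_0\,y\cdot\nabla\chi,
$$
where $[\Delta,\chi]=2\nabla\chi\cdot\nabla+\Delta\chi$. The function $\zeta$ is smooth and supported in $1\le|y|\le2$, and
\begin{equation}
\label{eq:2.4}
(A^*-\kappa_{-1})(\chi\Phi_0)=c_N\delta_0-\zeta.
\end{equation}

\subsection{Eigenfunctions}
For $\sigma=\pm1$ we choose an orthonormal basis $\{e_j\}_{j\ge0}$ of the radial functions in $L^2(\rho\,dy)$,
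an index set $\cJ$, and numbers $\kappa_j$, $a_j$ for $j\in\cJ$.

{\it The case $N=3$.} Let $\cJ=\{0,1,\dots\}$. On $v=rw$, $r=|y|$, the operator $A$ acts as $-v''-\frac\sigma2(rv'-v/2)$.
We impose the condition $v'(0)=0$ in place of $v(0)=0$, and let $e_j$ be the eigenfunctions.
Thus $re_j$ is a multiple of the Hermite polynomial $H_{2j}(r/2)$, multiplied by $e^{-r^2/4}$ if $\sigma=1$. We put
$$
\kappa_j=j+\frac14+\frac\sigma2,\qquad a_j=\lim_{r\to0}re_j.
$$

{\it The case $N=4,5$.} Let $\cJ=\{-1,0,1,\dots\}$. For $j\ge0$ let $e_j$ be the eigenfunctions of $A$.
They are multiples of the Laguerre polynomials $L_j^{(m)}(r^2/4)$, multiplied by $e^{-r^2/4}$ if $\sigma=1$. We put
$$
\kappa_j=j+\frac N4+\frac\sigma2,\qquad a_j=-\frac{c_Ne_j(0)}{\kappa_j-\kappa_{-1}}\quad(j\ge0),\qquad a_{-1}=1.
$$
We also put $e_{-1}=(A-\kappa_{-1})^{-1}(\zeta/\rho)$, which is not a member of the basis.
It is smooth and bounded. For $\sigma=-1$ this follows from the maximum principle, and for $\sigma=1$ we have $e_{-1}=(1-\chi)\Phi_0/\rho$.
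By \eqref{eq:2.4},
\begin{equation}
\label{eq:2.5}
\int e_j(\chi\Phi_0+\rho e_{-1})\,dy=-a_j,\qquad j\ge0.
\end{equation}

In both cases $Ae_j=\kappa_je_j$ for $y\ne0$ and $j\ge0$, and we fix the signs so that $a_j>0$.
The numbers $\kappa_j$, $j\in\cJ$, are at least $1$ apart, and $|\kappa_j|\ge1/4$.
The classical formulas for these polynomials give, for $j\ge0$,
\begin{equation}
\label{eq:2.6}
a_j^2\preceq(j+1)^{-1/2};\qquad e_j(0)^2=\frac{j+1}{8|S^3|}\quad\mbox{and}\quad a_j^2\preceq\frac1{j+1}\quad\mbox{if}\quad N=4.
\end{equation}
By elliptic regularity, the $C^2(B_2)$ norm of $e_j$ (of $re_j$ if $N=3$) is at most $C(j+2)^C$.
By Gaussian hypercontractivity, $\int_{|y|>2}e_j^4\rho\,dy\le C^{j+2}$.

\subsection{Preliminaries}
We use the following result of Aryan \cite[Theorem 1.1]{A}.
\begin{proposition}
\label{Prop:2.1}
Assume $(B)$. There are an integer $P\ge0$, signs $\iota_1,\dots,\iota_P$, positive continuous functions $\lambda_1,\dots,\lambda_P$
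and a radial $u^*\in\dot H^1$ such that, with $\lambda_{P+1}=\sqrt\tau$,
$$
\Big\|u(t)-\sum_{j=1}^P\iota_jW_{\lambda_j(t)}-u^*\Big\|_{\dot H^1}+\sum_{j=1}^P\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\to0\quad\mbox{as}\quad t\to T.
$$
If $T=\infty$, then $u^*=0$. If $T<\infty$, then $P\ge1$.
\end{proposition}

On the radial functions in $\dot H^1$ the form $\int(|\nabla\psi|^2-V_1\psi^2)$ has index one, and its kernel is spanned by $\Phi_1$ (see \cite{BE}).
Hence $L_1$ has one positive eigenvalue $\mu$. Its eigenfunction $Y$, normalized in $L^2$, decays exponentially and satisfies $\int Y\Phi_1=0$.
Put $Y_\nu=\nu^{-m}Y(\cdot/\nu)$. Fix $q=3N/m$ and define $\tilde q$ by $1/\tilde q=1/q+2/N$. Since $N\le5$, we have $1<\tilde q\le2$.
\begin{lemma}
\label{Lemma:2.1}
The following hold uniformly in $\nu>0$ for compactly supported radial $\psi$.
\newline
{\rm (i)} If $\int\psi V_\nu\Phi_\nu=0$, then $\|\psi\|_{L^q}\preceq\|L_\nu\psi\|_{L^{\tilde q}}$.
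\newline
{\rm (ii)} $\displaystyle\int V_\nu\psi^2\le(1-c)\int|\nabla\psi|^2+C\Big(\nu^m\int\psi V_\nu\Phi_\nu\Big)^2+C\Big(\nu^{-2}\int\psi Y_\nu\Big)^2$ for some $c>0$.
\end{lemma}
{\bf Proof.} By scaling let $\nu=1$. The operator $(-\Delta)^{-1}V_1$ is compact on $L^q$.
If $\psi$ is a fixed point, then $V_1\psi\in L^{2N/(N+2)}$, so $\psi\in\dot H^1$ and $\psi$ is a multiple of $\Phi_1$.
The Fredholm alternative and the Hardy--Littlewood--Sobolev inequality give (i).
The form above is positive definite on the functions annihilated by the two functionals in (ii),
and $\int V_1\psi^2$ is weakly continuous on $\dot H^1$. This gives (ii). $\Box$\vspace{5pt}

We also use a standard regularity property.
\begin{itemize}
\item[$(R)$] Suppose that, in a cylinder, a classical solution of \eqref{eq:2.2} is at each time the sum of a uniformly bounded function
and a function of sufficiently small $L^{p+1}$ norm. Then it is bounded in interior cylinders up to the final time, with a uniform bound.
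\end{itemize}
Indeed, the potential $|w|^{p-1}$ is bounded up to a term which is small in $L^{N/2}$.
The Brezis--Kato argument improves the integrability of $w$, and a bootstrap applies.

\section{Behavior of solutions near one bubble}
In what follows $\eta>0$ is small, and constants do not depend on it.
We call $w$ {\it locally $\eta$-close} if $\|w-W_{\nu_0}\|_{H^1(B_3)}\le\eta$ for some $\nu_0\in(0,\eta^2]$.
We call it {\it $\eta$-close} if, in addition, $w\in\cH$ and $|w|\le\eta$ for $|y|\ge1$.

If $w$ is locally $\eta$-close, the implicit function theorem gives a unique $\nu$ near $\nu_0$ such that
\begin{equation}
\label{eq:3.1}
\int\chi\ep V_\nu\Phi_\nu\,dy=0,\qquad \ep:=w-W_\nu,
\end{equation}
and $|\nu/\nu_0-1|+\|\ep\|_{H^1(B_3)}\preceq\|w-W_{\nu_0}\|_{H^1(B_3)}$. Along a solution, $\nu$ is a $C^1$ function of $s$.
Put $b=\|W_\nu\|_{L^2(B_2)}$, and note that $\nu^m\preceq b$. For $\nu\le r\le1$, a direct computation and the H\"older inequality give
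\begin{equation}
\label{eq:3.2}
r^{1/2}b\preceq\|W_\nu\|_{L^2(B_r)}\preceq\|w\|_{L^2(B_1)}+r\|\ep\|_{L^{p+1}(B_1)}.
\end{equation}
Define $c_1$ by $\int W_\nu\partial_\nu\Phi_\nu=-(2-m)c_1\nu^{1-m}$, and put
$$
Q=\int w\chi\Phi_\nu\,dy+c_1\nu^{2-m},\qquad
F(\nu)=\left\{
\begin{array}{ll}
\alpha\nu^{1/2}&(N=3),\\
\alpha|S^3|\,\nu|\log\nu|&(N=4),\\
3\alpha\|\Phi_1\|_{L^2}^2\,\nu^{1/2}&(N=5).
\end{array}\right.
$$
The function $\int W_\nu\chi\Phi_\nu+c_1\nu^{2-m}$ vanishes as $\nu\to0$, and its derivative is $m\alpha\nu^{m-1}\int\chi\Phi_\nu^2+O(\nu^{m+1})$. Hence
\begin{equation}
\label{eq:3.3}
Q=F(\nu)+\int\ep\chi\Phi_\nu\,dy+O(\nu^m).
\end{equation}
Note also that $\chi\Phi_0\in L^{2N/(N+2)}$, and that $\Phi_\nu-\Phi_0=O(\nu^{1/2})$ in this space.

\begin{lemma}
\label{Lemma:3.1}
Let $\sigma\in\{-1,0,1\}$, and let $w$ be a locally $\eta$-close solution of \eqref{eq:2.2}.
Put $\theta_0=\|w\|_{L^2(B_3)}+\|w_s\|_{L^2(B_3)}$. Then
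\begin{equation}
\label{eq:3.4}
\nu\preceq\|w\|_{L^2(B_3)},\qquad b+|\nu'|+\|\ep\|_{L^q(B_2)}\preceq\theta_0.
\end{equation}
Furthermore, both $Q'$ and $\int w_s\chi\Phi_\nu\,dy$ are equal to
\begin{equation}
\label{eq:3.5}
-\kappa_{-1}Q+\int w\zeta\,dy+O(\theta_0^2).
\end{equation}
\end{lemma}
{\bf Proof.} The first estimate holds because $\|W_\nu\|_{L^2(B_\nu)}\asymp\nu$ and $\|\ep\|_{L^2(B_\nu)}\preceq\eta\nu$.
Differentiating \eqref{eq:3.1} gives $\nu^{-m-1}|\nu'|\preceq\theta_0\|V_\nu\Phi_\nu\|_{L^2}\preceq\nu^{-m-1}\theta_0$.

By radial symmetry, $|w|+W_\nu\preceq|y|^{-m}$ in $B_3$, so $|w|^{p-1}\preceq|y|^{-2}$.
Testing \eqref{eq:2.2} with $|y|^2w$ times a cut-off function gives $\||y|\nabla w\|_{L^2(B_2)}\preceq\theta_0$.
Put $\cR=f(w)-W_\nu^p-V_\nu\ep$. Since $p>2$,
\begin{equation}
\label{eq:3.6}
L_\nu\ep+\cR=w_s-\frac\sigma2\Lambda w,\qquad|\cR|\preceq(W_\nu+|\ep|)^{p-2}\ep^2\preceq|y|^{m-2}\ep^2.
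\end{equation}
Therefore $\|L_\nu(\chi\ep)\|_{L^{\tilde q}}\preceq\theta_0+\nu^m+\eta\|\chi\ep\|_{L^q}$.
Lemma~\ref{Lemma:2.1}~(i), together with the one-dimensional Sobolev inequality on $1\le|y|\le2$, yields $\|\ep\|_{L^q(B_2)}\preceq\theta_0+b$.
Now \eqref{eq:3.2} with a small fixed $r$ gives $b\preceq\theta_0$, and \eqref{eq:3.4} follows. By the H\"older inequality,
\begin{equation}
\label{eq:3.7}
\int_{B_2}(|y|^{1-N}+|y|^{-5/2})|\ep|\,dy\preceq\theta_0,\qquad\int_{B_2}|y|^{-m-2}\ep^2\,dy\preceq\theta_0^2.
\end{equation}

We multiply \eqref{eq:3.6} by $\chi\Phi_\nu$ and integrate. By \eqref{eq:3.7}, the term $\cR$ contributes $O(\theta_0^2)$.
On $1\le|y|\le2$, both $\Phi_\nu$ and $W_\nu/(\alpha\nu^m)$ equal $\Phi_0+O(\nu^2)$ in $C^1$. Since $\int\Phi_0[\Delta,\chi]\Phi_0=0$, we get
$$
\int(L_\nu\ep)\chi\Phi_\nu=\int\ep[\Delta,\chi]\Phi_\nu=\int w[\Delta,\chi]\Phi_0+O(\theta_0^2).
$$
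By \eqref{eq:2.1} and \eqref{eq:3.7},
\begin{equation}
\label{eq:3.8}
\int w\chi\,\partial_\nu\Phi_\nu=-(2-m)c_1\nu^{1-m}+O(\theta_0).
\end{equation}
As $y\cdot\nabla\Phi_\nu=-2m\Phi_\nu-\nu\partial_\nu\Phi_\nu$, an integration by parts then gives
$$
\int(\Lambda w)\chi\Phi_\nu=-(2-m)Q-\int w\Phi_0\,y\cdot\nabla\chi+O(\theta_0^2).
$$
This proves \eqref{eq:3.5} for $\int w_s\chi\Phi_\nu$. By \eqref{eq:3.8}, $Q'$ differs from that integral by $O(|\nu'|\theta_0)$. $\Box$\vspace{5pt}

For the absence of bubble trees see \cite{TK}. It follows quickly from Lemma~\ref{Lemma:3.1}, so we include a proof.
\begin{theorem}
\label{Theorem:3.1}
Assume $(B)$, and also $(G)$ if $T=\infty$. Then $P\le1$ in Proposition~{\rm\ref{Prop:2.1}}.
If $P=1$ and $\iota_1=1$, then for every $\eta>0$ the function $w(s)$ is $\eta$-close for large $s$.
Moreover $\|w(s)\|\to0$ and $\lambda_1\sim\sqrt\tau\,\nu$.
\end{theorem}
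{\bf Proof.} Suppose $P\ge2$, and let $\iota_1=1$ without loss of generality. Fix a small $r>0$, let $t_n\to T$, and put
$$
l_n=r\lambda_2(t_n),\qquad w_n(y,s)=l_n^mu(l_ny,t_n+l_n^2s),\qquad0\le s\le1.
$$
By $(B)$ and the energy identity, $\partial_tu\in L^2({\bf R}^N\times(0,T))$. Hence $\partial_sw_n\to0$ in $L^2({\bf R}^N\times(0,1))$,
and $w_n(s)\to\iota_2W_{1/r}$ in $L^2_{loc}$, uniformly in $s$.
So at each time exactly one of the scales is $(1+o(1))\lambda_2(t_n)$, and by continuity it is always $\lambda_2$.
Thus $w_n$ is locally $\eta$-close if $r$ is small. Moreover $\nu\to0$ and $\ep\to\iota_2W_{1/r}$ in $H^1(B_3)$, uniformly in $s$.
By \eqref{eq:3.3}, $Q(1)-Q(0)\to0$. We integrate \eqref{eq:3.5} with $\sigma=0$ and obtain
$\int W_{1/r}\zeta=O(r^{2m})$. But $\int\zeta=c_N$ by \eqref{eq:2.4}, so the left side is $\alpha c_Nr^m(1+O(r^2))$.
This is impossible for small $r$.

Let $P=1$ and $\iota_1=1$. A radial $v\in\dot H^1$ satisfies $|x|^m|v(x)|\preceq\|v\|_{\dot H^1}$, and $|x|^mv(x)\to0$ as $x\to0$.
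Hence Proposition~\ref{Prop:2.1} gives all the remaining assertions, except $\|w\|\to0$ when $\sigma=1$.
In that case $A\ge1$. Testing \eqref{eq:2.2} with $(1-\chi)^2w\rho$ gives
$\frac d{ds}\|(1-\chi)w\|^2\le-\|(1-\chi)w\|^2+o(1)$, which completes the proof. $\Box$\vspace{5pt}

For the rest of this section $\sigma=\pm1$, and $w$ is an $\eta$-close solution of \eqref{eq:2.2}. We define its {\it moments} by
$$
M_j=\langle w,e_j\rangle\quad(j\ge0),\qquad M_{-1}=Q+\langle w,e_{-1}\rangle\quad(N=4,5),
$$
and we put
$$
\begin{array}{c}
\displaystyle n=\Big(\sum_{j\in\cJ}M_j^2\Big)^{1/2},\qquad\theta=n+\|w_s\|,\qquad\phi=w-\chi W_\nu,\qquad z=\|\phi\|_\cH+b,\vspace{3pt}\\
\displaystyle D=\cE(w)-\frac1N\int|\nabla W_1|^2dy,\qquad\gamma=\nu^{-2}\int\chi\ep Y_\nu\,dy.
\end{array}
$$
Thus $D$ is the excess of energy over that of a bubble, and $\gamma$ is the unstable component of $\ep$.
Note that $\nu\preceq\|w\|\le n$ and $\theta_0\preceq\theta$.

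\begin{lemma}
\label{Lemma:3.2}
{\rm (i)} $|D|\preceq z^2\preceq n^{1/2}\theta^{3/2}+\nu^{1/2}\theta^2$. In particular $z\preceq\theta$.
\newline
{\rm (ii)} $D\ge cz^2-C(\gamma^2+\|w\|^2)$ for some $c>0$.
\newline
{\rm (iii)} $|\nu^2\gamma'-\mu\gamma|\preceq\eta z$.
\end{lemma}
{\bf Proof.} We have $|y||\nabla W_\nu|\preceq W_\nu$, $|y|^2V_\nu\preceq1$, and $\rho=1+O(|y|^2)$ on $B_2$.
Hence $E:=f(\chi W_\nu)-A(\chi W_\nu)$ satisfies $\|E\|\preceq b$, and the value of $D$ at $\chi W_\nu$ is $O(b^2)$.
We expand, using the Sobolev inequality in $B_2$ and $|w|\le\eta$ outside:
\begin{equation}
\label{eq:3.9}
D=\frac12\langle A\phi,\phi\rangle-\frac12\int\chi^{p-1}V_\nu\phi^2\rho-\langle E,\phi\rangle+O(b^2+\eta z^2).
\end{equation}
Thus $|D|\preceq z^2$. Next we test $A\phi=E-w_s+f(w)-f(\chi W_\nu)$ with $\phi$. By \eqref{eq:2.1} and \eqref{eq:3.7},
$$
\|\phi\|_\cH^2\preceq\theta\|\phi\|+\int_{B_2}V_\nu\phi^2\preceq\theta(n+b)+\nu^{1/2}\theta^2.
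$$
Inequality \eqref{eq:3.2} with $r=\max\{\nu,n/\theta\}$ gives $b\preceq(n\theta)^{1/2}+\nu^{1/2}\theta$, and (i) follows.

For (ii) put $\psi=\chi\rho^{1/2}\phi$. Then
$$
\int|\nabla\psi|^2\le\langle A\phi,\phi\rangle+C\|\phi\|^2,\qquad\int\chi^{p-1}V_\nu\phi^2\rho\le\int V_\nu\psi^2+C\|\phi\|^2.
$$
Since $|\psi-\chi\ep|\preceq|y|^2(|\phi|+W_\nu)$, the two functionals in Lemma~\ref{Lemma:2.1}~(ii) are $O(|\gamma|+\|\phi\|+b)$.
Hence \eqref{eq:3.9} gives $D\ge cz^2-C(\gamma^2+\|w\|^2+b^2)$. The term $b^2$ is absorbed by \eqref{eq:3.2} with a small fixed $r$.

For (iii) we use
$$
\ep_s=L_\nu\ep+\cR+\frac\sigma2\Lambda\ep-\Big(\nu'+\frac{\sigma\nu}2\Big)\partial_\nu W_\nu.
$$
Put $z_0=\|\ep\|_{H^1(B_2)}+\nu^m$, so that $z_0\preceq\min\{\eta,z\}$.
Inserting this equation into the derivative of \eqref{eq:3.1} gives $\nu|\nu'|\preceq z_0+\nu^2$.
We then insert it into $\gamma'$. Since $L_\nu Y_\nu=\mu\nu^{-2}Y_\nu$, $\int Y_\nu\partial_\nu W_\nu=0$ and $Y$ decays exponentially, we obtain
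$|\nu^2\gamma'-\mu\gamma|\preceq(z_0+\nu^2)z_0$. $\Box$\vspace{5pt}

The next lemma gives the equations for the moments, and shows how $\nu$ is read off from them. Put
$$
\Sigma_J=\Big(\sum_{j\le J}a_j^2\Big)^{1/2},\qquad
(\beta_j,\tilde b)=\left\{
\begin{array}{ll}
(0,\ \nu)&\mbox{if}\quad N=3,5,\vspace{2pt}\\
(\alpha c_Ne_j(0),\ \nu|\log\nu|^{1/2})&\mbox{if}\quad N=4.
\end{array}\right.
$$
\begin{lemma}
\label{Lemma:3.3}
{\rm (i)} For $j\in\cJ$ we have $M_j'+\kappa_jM_j=\beta_j\nu+g_j+r_j$, where
$$
|r_j|\le C(j+2)^C(\theta^2+\nu^{1/2}\theta),\qquad\sum_jg_j^2\preceq\eta^2n^2,\qquad|g_j|\le C^{j+2}n^{3/2}.
$$
{\rm (ii)} For $J\ge2$,
$$
\Big(\sum_{j>J}M_j^2\Big)^{1/2}\preceq J^{-1/2}z+\tilde b,\qquad
\Big|F(\nu)-\sum_{j\le J}a_jM_j\Big|\preceq(J^{-1/4}+\nu^{1/2})z+\Sigma_J\tilde b.
$$
In particular $F(\nu)\preceq n+z$.
\end{lemma}
{\bf Proof.} Put $g_j=\int_{|y|>2}f(w)e_j\rho$. For $|y|>2$ we have $|f(w)|\le\min\{\eta|w|,|w|^{3/2}\}$.
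So the bounds on $g_j$ follow from the Bessel and H\"older inequalities.

Let $N=4,5$. Then $M_j'+\kappa_jM_j=\langle f(w),e_j\rangle$ for $j\ge0$.
For $j=-1$ the same holds up to $O(\theta^2)$, by \eqref{eq:3.5} and the definition of $e_{-1}$.
In $B_2$ we write $f(w)=W_\nu^p+V_\nu\ep+\cR$. By \eqref{eq:2.1} and \eqref{eq:3.7}, the last two terms are $O(\nu^{1/2}\theta+\theta^2)$ in $L^1(B_2)$.
The first contributes $\alpha c_Ne_j(0)\nu^m+O((j+2)^C\nu^{m+1})$. Since $\nu^m\preceq\nu^{1/2}\theta$ for $N=5$, (i) follows.

Let $N=3$. Then $\|\Phi_\nu-\Phi_0\|_{L^2}\preceq\nu^{1/2}\preceq\theta$. So Lemma~\ref{Lemma:3.1} and \eqref{eq:2.4} give
$$
\frac d{ds}\int w\chi\Phi_0=-\int w\,A^*(\chi\Phi_0)+O(\theta^2),
$$
where $A^*$ is applied pointwise for $y\ne0$. The function $\psi_j=\rho e_j-a_j\chi\Phi_0$ is locally in $H^2$,
so we can test \e{}quation \eqref{eq:2.2} with it. In $B_2$ we have $|\psi_j|\le C(j+2)^C|y|$, and
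$\int_{B_2}|w|^5|y|\preceq\nu^{3/2}+\theta^2\preceq\theta^2$. Combining the two identities gives (i).

For (ii) let $\psi=\phi$ if $N=4,5$, and $\psi=\phi+\alpha\nu^{1/2}\chi\Phi_0$ if $N=3$.
Then $\|w-\psi\|\preceq\tilde b$. Also $\psi$ lies in the form domain of the operator which defines the $e_j$, and
$\sum_{j\ge0}(j+1)\langle\psi,e_j\rangle^2\preceq z^2$. Furthermore
$$
\sum_{j\ge0}a_j\langle\psi,e_j\rangle=\left\{
\begin{array}{ll}
\lim_{r\to0}r\psi=F(\nu)&\mbox{if}\quad N=3,\vspace{3pt}\\
F(\nu)-M_{-1}+O(\tilde b+\nu^{1/2}z)&\mbox{if}\quad N=4,5,
\end{array}\right.
$$
where the second line comes from \eqref{eq:2.5} and \eqref{eq:3.3}.
Now (ii) follows from \eqref{eq:2.6} and the Schwarz inequality. $\Box$\vspace{5pt}

We record a consequence. Let $I$ be an interval of length at most $1$ on which $\|\theta\|_{L^2(I)}+\sup_In\le B$, with $B$ small. Then
\begin{equation}
\label{eq:3.10}
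\int_I|g_j+r_j|\,ds\le C^{j+2}B^{3/2},\qquad\int_I|\beta_j|\nu\,ds\preceq\frac{(j+2)^{1/2}B}{|\log B|}.
\end{equation}

\section{Main Theorems}
The functions $R_k^\pm$ were defined in \eqref{eq:1.2} and \eqref{eq:1.3}. Recall that $N\in\{3,4,5\}$ and that $\varphi$ is radial.
\begin{theorem}
\label{Theorem:4.1}
Let $u$ be a global solution of \eqref{eq:1.1} satisfying $(B)$ and $(G)$. Then exactly one of the following holds.
\vspace{3pt}\newline
{\rm (i)} $|u(x,t)|\le C(e^{t\Delta}|\varphi|)(x)$ in ${\bf R}^N\times(0,\infty)$.
\vspace{3pt}\newline
{\rm (ii)} There are $\iota=\pm1$, $c>0$ and an integer $k\ge0$ such that, with $\lambda(t)=cR_k^+(t)$,
$$
\|u(t)-\iota W_{\lambda(t)}\|_{\dot H^1}\to0,\qquad\|u(t)\|_{L^\infty}\sim\alpha\lambda(t)^{-m}\qquad\mbox{as}\quad t\to\infty.
$$
\end{theorem}
\begin{theorem}
\label{Theorem:4.2}
Let $u$ be a solution of \eqref{eq:1.1} satisfying $(B)$, with $T<\infty$.
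Then there are $\iota=\pm1$, $c>0$, an integer $k\ge1$ and $u^*\in\dot H^1$ such that, with $\lambda(t)=cR_k^-(t)$,
$$
\|u(t)-\iota W_{\lambda(t)}-u^*\|_{\dot H^1}\to0,\qquad\|u(t)\|_{L^\infty}\sim\alpha\lambda(t)^{-m}\qquad\mbox{as}\quad t\to T.
$$
\end{theorem}
\begin{theorem}
\label{Theorem:4.3}
Every $k\ge0$ in Theorem~{\rm\ref{Theorem:4.1}~(ii)} and every $k\ge1$ in Theorem~{\rm\ref{Theorem:4.2}} occurs
for some radial Lipschitz initial function with compact support.
\end{theorem}
We add some comments.
\begin{itemize}
\item In case (i) of Theorem~\ref{Theorem:4.1} we have $|u|^{p-1}\preceq(1+t)^{-N(p-1)/2}$, so the expansions of \cite{IK} apply.
Case (ii) lists all the solutions of our class which that theory does not reach.
\item The proof also gives the profile in the region $|x|\asymp\sqrt\tau$. Namely, $\iota w/\|w\|$ converges in $L^2(\rho\,dy)$
to $e_k$ if $N=3$, and to $e_{k-1}$ if $N=4,5$ and $k\ge1$. Hence $u(t)$ changes sign at least $k$ times for $t$ near $T$.
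\item Some decay of $\varphi$ is needed in Theorem~\ref{Theorem:4.1}, since algebraic tails produce a continuum of rates \cite{DMW3}, \cite{LWZZ}.
Nonradial solutions and the case $N=6$ are not treated here.
\end{itemize}

\section{Proof of Theorems \ref{Theorem:4.1} and \ref{Theorem:4.2}}
We begin with the weighted estimate. The case $s_1<\infty$ is needed only in Section~6.
\begin{lemma}
\label{Lemma:5.1}
For each $d\in(0,1/4]$ there are $\eta$, $C>0$ with the following property.
Let $w$ be an $\eta$-close solution of \eqref{eq:2.2} on $[s_0,s_1]$, or on $[s_0,s_1)$ with $s_1=\infty$ and $D\ge0$. Assume
$$
\Theta:=\Big(\int_{s_0}^{s_1}\|w_s\|^2ds\Big)^{1/2}+\sup n\le\eta,\qquad 2\le K\le|\log\Theta|^{3/2}.
$$
Let $\omega>0$ be a locally Lipschitz function such that $\omega\theta\in L^2(s_0,s_1)$,
and such that $\omega'/\omega$ takes values in an interval $I\subset[-K,K]$ of length at most $1$.
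Write $\|g\|_\omega=\|\omega g\|_{L^2(s_0,s_1)}$, and put
$$
S=\omega(s_0)\big(n(s_0)+|D(s_0)|^{1/2}\big)+\sum_{j\in\cI}\|M_j\|_\omega+\omega(s_1)|\gamma(s_1)|.
$$
If $s_1<\infty$, then $\cI=\{j:\kappa_j<\sup I+d\}$. If $s_1=\infty$, then $\cI=\{j:{\rm dist}(\kappa_j,I)<d\}$ and the last term is omitted. Then
$$
\|\theta\|_\omega+\sup\,\omega\big(n+D_+^{1/2}\big)\le CK^3S.
$$
\end{lemma}
{\bf Proof.} Put $X=S+\|n\|_\omega$, $\ell=|\log\Theta|$ and $J=\lceil\ell^{16}\rceil$. In this proof $o(1)$ refers to $\eta\to0$.
We have $\nu\preceq\Theta$, and $J^C\Theta^{1/2}=o(1)$ for every fixed $C$.

{\it The dissipation.} By \eqref{eq:2.3} and Lemma~\ref{Lemma:3.2}~(i),
\begin{equation}
\label{eq:5.1}
\int_{s_0}^s\omega^2\|w_s\|^2+\omega(s)^2D(s)\le S^2+CK\big(X^{1/2}\|\theta\|_\omega^{3/2}+\Theta^{1/2}\|\theta\|_\omega^2\big).
\end{equation}
If $s_1=\infty$, we drop the term with $D$. If $s_1<\infty$, we use Lemma~\ref{Lemma:3.2}~(ii) and integrate $(\omega^2\|w\|^2)'$ to get
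$-\omega(s_1)^2D(s_1)\preceq S^2+KX\|\theta\|_\omega$. In both cases the Young inequality gives
\begin{equation}
\label{eq:5.2}
\|\theta\|_\omega\preceq K^2X\le\ell^3X.
\end{equation}

{\it The bubble and the high moments.} If $N=3,5$, then $\tilde b\preceq\Theta^{1/2}F(\nu)$.
If $N=4$, then $\tilde b\preceq\ell^{-1/2}F(\nu)$, $\nu\preceq\ell^{-1}F(\nu)$ and $\Sigma_J^2\preceq\log\ell$.
In all cases $\Sigma_J\tilde b=o(1)F(\nu)$. So Lemma~\ref{Lemma:3.3}~(ii) and \eqref{eq:5.2} give $\|F(\nu)\|_\omega\preceq\Sigma_JX$.
It follows that $\|\tilde b\|_\omega=o(X)$ and
\begin{equation}
\label{eq:5.3}
\sum_{j>J}\|M_j\|_\omega^2=o(X^2);\qquad\|\nu\|_\omega^2\preceq\ell^{-2}(\log\ell)X^2\quad\mbox{if}\quad N=4.
\end{equation}

{\it The low moments.} Let $j\le J$, $j\notin\cI$, and $d_j={\rm dist}(\kappa_j,I)\ge d$.
In the equation for $\omega M_j$, the coefficient $\omega'/\omega-\kappa_j$ has a fixed sign and modulus at least $d_j$.
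We integrate from $s_0$ if it is negative. If it is positive, then $s_1=\infty$, and we integrate from $\infty$.
For any splitting $M_j'+\kappa_jM_j=h_1+h_2$ this gives
$$
\|M_j\|_\omega\preceq\omega(s_0)|M_j(s_0)|+\|\omega h_1\|_{L^1}+d_j^{-1}\|h_2\|_\omega.
$$
We use Lemma~\ref{Lemma:3.3}~(i), and take for $h_1$ the part of $r_j$ which is bounded by $CJ^C\|w_s\|^2$.
Since $\int\omega\|w_s\|^2\le\Theta\|\theta\|_\omega$, the terms $r_j$ contribute in total $O(J^C\Theta^{1/2}\|\theta\|_\omega)=o(X)$.
The terms $g_j$ contribute $O(\eta X)$. If $N=4$, then by \eqref{eq:2.6} and \eqref{eq:5.3},
$$
\sum_{j\le J,\ j\notin\cI}\frac{\beta_j^2}{d_j^2}\,\|\nu\|_\omega^2\preceq(K+\log J)\,\ell^{-2}(\log\ell)X^2=o(X^2).
$$

Summing over all $j$ gives $\|n\|_\omega\le CS+o(X)$, so $X\preceq S$.
The bounds for $\theta$ and $D$ follow from \eqref{eq:5.2} and \eqref{eq:5.1}.
The bound for $n$ follows by integrating $(\omega^2n^2)'$, because $|(n^2)'|\preceq\theta^2$. $\Box$

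\begin{proposition}
\label{Prop:5.1}
Let $w$ be a solution of \eqref{eq:2.2} which, for every $\eta>0$, is $\eta$-close for large $s$. Assume $\|w(s)\|\to0$.
Then there are $c>0$ and $i\in\cJ$ with $\kappa_i>0$ such that, as $s\to\infty$,
$$
F(\nu)\sim a_iM_i,\qquad n\sim M_i\sim\left\{
\begin{array}{ll}
c\,e^{-\kappa_is}s^{-1/(2\kappa_i)}&\mbox{if}\quad N=4\ \mbox{and}\ i\ge0,\vspace{3pt}\\
c\,e^{-\kappa_is}&\mbox{otherwise}.
\end{array}\right.
$$
\end{proposition}
{\bf Proof.} By \eqref{eq:3.3}, $n\to0$. By Lemma~\ref{Lemma:3.2}~(ii), the nonincreasing function $D$ is bounded below, and $z$ is bounded.
Hence $\int^\infty\|w_s\|^2<\infty$, so $\theta\to0$ along a sequence. By Lemma~\ref{Lemma:3.2}~(i), $D(s)=\int_s^\infty\|w_s\|^2$. Put
$$
\Theta(s)=D(s)^{1/2}+\sup_{s'\ge s}n(s').
$$
Then $\Theta(s)\to0$, and $\Theta(s)>0$ for all $s$ because $\nu\preceq n$.
As $\gamma$ is bounded, Lemma~\ref{Lemma:3.2}~(iii) implies $|\gamma(s)|\preceq\eta\sup_{s'\ge s}z(s')$.
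With Lemma~\ref{Lemma:3.2}~(ii) and Lemma~\ref{Lemma:3.3}~(ii) we conclude that
\begin{equation}
\label{eq:5.4}
z+F(\nu)\preceq\Theta.
\end{equation}
Let $\kappa_*\in[0,\infty]$ be the supremum of the numbers $\kappa$ for which $e^{\kappa s}\theta$ is square integrable near $\infty$.

\vspace{3pt}
{\it Step 1: $\kappa_*$ is finite.} Suppose not. Let $s_0$ be large, and put $\ell=|\log\Theta(s_0)|$.
Choose $K\in[\ell^{3/2}/2,\ell^{3/2}]$ at distance at least $1/4$ from all the $\kappa_j$.
Lemma~\ref{Lemma:5.1} with $d=1/4$ and $\omega=e^{Ks}$ gives
$$
\Theta(s)\le CK^3e^{-K(s-s_0)}\Theta(s_0),\qquad s\ge s_0.
$$
Thus $|\log\Theta|$ doubles within the time $4\ell^{-1/2}$. When we repeat the argument, these times form a convergent series.
So $\Theta$ vanishes at a finite time, which is a contradiction.

\vspace{3pt}
{\it Step 2: $\kappa_*=\kappa_i$ for some $i\in\cJ$.} Otherwise choose a small $d$ such that $|\kappa_j-\kappa_*|>2d$ for all $j$, and fix a large $s_0$.
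Apply Lemma~\ref{Lemma:5.1} with $\omega=e^{\kappa_*s-d|s-s_2|}$, where $s_2>s_0$.
It shows that $\int_{s_0}^{s_2}e^{2(\kappa_*+d)s}\theta^2ds$ is bounded independently of $s_2$.
This contradicts the definition of $\kappa_*$. Hence $\kappa_*=\kappa_i\ge1/4$.

\vspace{3pt}
{\it Step 3: $M_i$ controls $\Theta$.} Put $Z=e^{\kappa_is}M_i$.
By Lemma~\ref{Lemma:5.1} with $\omega=e^{(\kappa_i-1/8)s}$, we have $Z=O(e^{s/8})$. So, for a large fixed $s_0$,
$$
Z^*(s):=e^{-s/5}+\sup_{s'\ge s_0}e^{-|s-s'|/5}|Z(s')|
$$
is finite, and $Z^*(s')\le e^{|s-s'|/5}Z^*(s)$.
Next we take the nondecreasing weight $\omega=e^{\kappa_is-|s-s_2|/4}$, for which $\cI=\{i\}$.
Lemma~\ref{Lemma:5.1} gives $e^{\kappa_is_2}\Theta(s_2)\preceq Z^*(s_2)$.
By \eqref{eq:3.10}, the oscillation of $Z$ on $[s,s+1]$ is therefore $o(Z^*(s))$.
Summing over unit intervals, we find $|Z(s')-Z(s)|\le\frac12e^{|s-s'|/5}Z^*(s)$ for large $s$ and $s'$. Hence
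$$
e^{\kappa_is}\Theta(s)\preceq Z^*(s)\preceq|Z(s)|+e^{-s/5}.
$$
Since $\kappa_*=\kappa_i$, the inequality $|Z(s)|\ge e^{-s/5}$ holds at arbitrarily large times.
By the bound on the oscillation, it persists when $s$ is increased by $1$. Consequently
\begin{equation}
\label{eq:5.5}
\Theta\asymp|M_i|,\qquad\sup_{0\le h\le1}\left|\frac{Z(s+h)}{Z(s)}-1\right|\to0\quad\mbox{as}\quad s\to\infty.
\end{equation}

{\it Step 4: the asymptotics.} For $j\ne i$ we integrate the equation for $M_j$ from $s_0$ if $j>i$, and from $\infty$ if $j<i$.
Since $|\kappa_j-\kappa_i|\ge1$, \eqref{eq:3.10} and \eqref{eq:5.5} give
$$
|M_j|\le\big(C^{j+2}e^{-s/10}+C(j+2)^{1/2}s^{-1}\big)|M_i|.
$$
By \eqref{eq:5.4}, $z\preceq|M_i|$ and $\tilde b\preceq s^{-1/2}|M_i|$. Lemma~\ref{Lemma:3.3}~(ii) with $J=\lceil s^{1/4}\rceil$ now yields
\begin{equation}
\label{eq:5.6}
n\sim|M_i|,\qquad F(\nu)=a_iM_i\big(1+O(s^{-1/16})\big).
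\end{equation}
In particular $M_i>0$. By \eqref{eq:3.10} and \eqref{eq:5.5}, the function $Z'/Z-\beta_i\nu/M_i$ is integrable near $\infty$.
If $\beta_i=0$, then $Z$ has a positive limit. This covers $N=3,5$.
It also covers $N=4$, $i=-1$, since then $\sigma=1$ and $e_{-1}(0)=0$.

Let $N=4$ and $i\ge0$. By \eqref{eq:5.6}, $\nu/M_i=O(1/s)$. Hence $\log Z=O(\log s)$ and $|\log\nu|=\kappa_is+O(\log s)$.
We have $c_N=2|S^3|$ and $\kappa_i-\kappa_{-1}=i+1$. So \eqref{eq:2.6} and \eqref{eq:5.6} give
$$
\frac{\beta_i\nu}{M_i}=-\frac{c_N^2e_i(0)^2}{|S^3|(i+1)}\,\frac{1+O(s^{-1/16})}{|\log\nu|}=-\frac1{2\kappa_is}+O(s^{-17/16}).
$$
Therefore $s^{1/(2\kappa_i)}Z$ has a positive limit. $\Box$\vspace{7pt}

\noindent
{\bf Proof of Theorems \ref{Theorem:4.1} and \ref{Theorem:4.2}.}
By Theorem~\ref{Theorem:3.1}, $P\le1$. If $P=0$, then $T=\infty$ and $\|u(t)\|_{L^{p+1}}\to0$.
By $(R)$, scaling and interior regularity, $\|u(t)\|_{L^\infty}^{p-1}=o(1/t)$.
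The comparison principle gives $|u|\preceq(1+t)^{1/2}e^{t\Delta}|\varphi|$.
Hence $\|u(t)\|_{L^\infty}^{p-1}$ is integrable, and a second comparison gives case (i).
It excludes case (ii), because it implies $\|u(t)\|_{L^{p+1}}\to0$.

Let $P=1$. Replacing $u$ by $-u$ if necessary, we apply Theorem~\ref{Theorem:3.1} and Proposition~\ref{Prop:5.1}.
Put $k=i$ if $N=3$, and $k=i+1$ if $N=4,5$. The condition $\kappa_i>0$ means $k\ge0$ for $\sigma=1$, and $k\ge1$ for $\sigma=-1$.
Inverting $F$, we find that $\nu$ is asymptotic to a positive multiple of
$$
e^{-2\kappa_is}\ \ (N=3,5),\qquad e^{-\kappa_is}s^{-1-\frac1{2\kappa_i}}\ \ (N=4,\ i\ge0),\qquad e^{-s/2}s^{-1}\ \ (N=4,\ i=-1).
$$
Since $\lambda_1\sim\sqrt\tau\,\nu$ and $\tau=e^{\sigma s}$, this is $\lambda_1\sim cR_k^\pm$.

Finally we rescale $u$ by $\lambda(t)$ on the time interval $[t-\lambda(t)^2,t]$, on which $\lambda$ is asymptotically constant.
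By $(R)$ and interior regularity, the rescaled functions converge locally uniformly to $W_1$ at the final time.
Together with $|u|\preceq|x|^{-m}$ this gives $\|u(t)\|_{L^\infty}\sim\alpha\lambda(t)^{-m}$. $\Box$

\section{Application to the existence of solutions with a given rate}
{\bf Proof of Theorem \ref{Theorem:4.3}.}
Fix $\sigma=\pm1$ and $i\in\cJ$ with $\kappa_i>0$. We solve \eqref{eq:2.2} for $s\ge0$, with $\tau=1+\sigma t$.
Fix $\varepsilon\in(0,1)$ such that $3\varepsilon\sum_{j<i}a_j\le a_i/2$. Let $\delta>0$ be small. In this proof $o(1)$ refers to $\delta\to0$.

\vspace{3pt}
{\it The initial functions.} Let $\xi=(\xi_*,(\xi_j)_{j<i})$ range over the cube $|\xi|_\infty\le1$.
Put $x_i=\delta$ and $x_j=\varepsilon\delta\xi_j$ for $j<i$, and let $\nu_0$ be the small root of $F(\nu_0)=\sum_{j\le i}a_jx_j$. Define
$$
w(0)=\chi W_{\nu_0}+\varepsilon\delta\xi_*\chi Y_{\nu_0}+\chi\Big(\frac y{|\log\delta|}\Big)\sum_{0\le j\le i}x_je_j.
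$$
If $N=3$, we subtract $F(\nu_0)\chi\Phi_0$ from the right side, which cancels the singularity.
Then $w(0)$ is Lipschitz with compact support. At $s=0$ we have $\nu=\nu_0(1+O(\delta))$, $z\preceq\delta$ and $\tilde b=o(\delta)$. Hence
$$
\gamma=\varepsilon\delta\xi_*+o(\delta),\qquad M_j=x_j+o(\delta)\quad(j\le i),\qquad\sum_{j>i}M_j^2=o(\delta^2),
$$
where for $j=-1$ we use Lemma~\ref{Lemma:3.3}~(ii). Put
$$
Z=e^{\kappa_is}M_i,\qquad\Xi(\xi,s)=\frac{(\gamma,(M_j)_{j<i})}{\varepsilon M_i},\qquad\mbox{so that}\quad\Xi(\xi,0)=\xi+o(1).
$$

{\it A priori estimates.} Let $s^*(\xi)$ be the supremum of the times $s_1$ such that $w$ exists on $[0,s_1]$ and satisfies there
\begin{itemize}
\item[(a)] $z+n\le\delta^{1/2}$, and $|w|\le2\delta^{1/2}$ for $|y|\ge1$;
\item[(b)] $0<Z(s')\le2e^{|s-s'|/8}Z(s)$ for all $s$, $s'$;
\item[(c)] $|\Xi|_\infty\le3$.
\end{itemize}
On such an interval $w$ is $\eta$-close with $\eta=o(1)$. Also $\Theta=o(1)$, by \eqref{eq:2.3} and Lemma~\ref{Lemma:3.2}~(i).
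We apply Lemma~\ref{Lemma:5.1} with $\omega=e^{\kappa_is-|s-s_2|/4}$, where $s_2\in[0,s_1]$.
Here $\cI=\{j\le i\}$, and $S\preceq Z(s_2)$ by (b) and (c). With Lemma~\ref{Lemma:3.2}~(ii) we obtain
\begin{equation}
\label{eq:6.1}
\|\theta\|_{L^2([s,s+1]\cap[0,s_1])}+n(s)+z(s)\preceq M_i(s)\preceq\delta e^{-s/8}.
\end{equation}

This improves the first part of (a). For $\sigma=1$ it also improves the second part, by the radial Sobolev inequality.
For $\sigma=-1$ we use the function
$$
\Psi(x)=\delta^{1/2}|x|^{-m}\min\{|x|,|x|^{-1}\}^{1/4}.
$$
Since $0<m\pm1/4<2m$, it is a supersolution of \eqref{eq:1.1} for small $\delta$.
It dominates $|u|$ at $t=0$ for $|x|\ge1$, and by \eqref{eq:6.1} also on $|x|=\sqrt\tau$. Hence
\begin{equation}
\label{eq:6.2}
|u(x,t)|\le\Psi(x)\quad\mbox{for}\quad|x|\ge\sqrt\tau.
\end{equation}
Thus $|w|\le\delta^{1/2}e^{-s/8}$ for $|y|\ge1$, and (a) is improved.

By \eqref{eq:3.10} and \eqref{eq:6.1}, for each fixed $j$ the integral of $|M_j'+\kappa_jM_j|$ over $[s,s+1]\cap[0,s_1]$ is $o(M_i(s))$.
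For $j=i$ this improves (b). For $j>i$ it gives $M_j=o(M_i)$.
So Lemma~\ref{Lemma:3.3}~(ii) with a large fixed $J$, together with (c), yields $F(\nu)\ge a_iM_i/4$.
Thus $\nu$ stays away from zero on bounded time intervals, and $w$ stays bounded there by $(R)$.
We conclude that, if $s^*(\xi)<\infty$, then $w$ exists beyond $s^*(\xi)$ and $|\Xi(\xi,s^*(\xi))|_\infty=3$.

For $j<i$ the same estimate gives $e^{\kappa_j(s'-s)}M_j(s')=M_j(s)+o(M_i(s))$ whenever $s\le s'\le s_1$.
By Lemma~\ref{Lemma:3.2}~(iii) and \eqref{eq:6.1}, $|\gamma|$ increases after any time at which $|\gamma|\ge\varepsilon M_i/2$. Therefore:
\begin{itemize}
\item[(d)] once a component of $\Xi$ has modulus at least $1/2$, it keeps its strict sign up to the time $s^*(\xi)$.
\end{itemize}

{\it The choice of $\xi$.} Suppose that $s^*(\xi)<\infty$ for every $\xi$. The equation
$$
\max_{0\le s'\le s}|\Xi(\xi,s')|_\infty+\frac s{1+s}=2
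$$
has a strictly increasing left side. So it has a unique root $s(\xi)\in(0,s^*(\xi))$, which depends continuously on $\xi$.
At this root the maximum exceeds $1$. Hence, by (d), the continuous map $\xi\mapsto\Xi(\xi,s(\xi))$ has no zero.
On the other hand, on the face of the cube where a component of $\xi$ equals $\pm1$, (d) shows that the corresponding component of this map has the sign $\pm$.
This contradicts the Poincar\'e--Miranda theorem.

Thus $s^*(\xi)=\infty$ for some $\xi$. By \eqref{eq:6.1} and \eqref{eq:6.2}, Proposition~\ref{Prop:5.1} applies to this solution,
and its index is $i$ because $n\asymp M_i$. If $\sigma=1$, then $\rho\ge1$, and $(B)$ follows from \eqref{eq:6.1}.
If $\sigma=-1$, then \eqref{eq:6.1} and \eqref{eq:6.2} bound $\|u(t)\|_{L^{p+1}}$, and $(B)$ follows because the energy of $u$ is nonincreasing.
Hence $u$ has the rate which corresponds to $i$. $\Box$

\end{document}
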